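\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
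\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tD}{\widetilde{D}}
\newcommand{\dG}{G^\vee}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\QCoh}{\mathrm{QCoh}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ms}{\operatorname{ss}}
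\newcommand{\MS}{\operatorname{SS}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Irregular automorphic sheaves and the wild spectral action}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct the spectral action in the Betti geometric Langlands program with wild ramification, for every reductive group, every curve and every irregular class. The automorphic objects are Tamarkin sheaves on the moduli of bundles, with the Novikov parameter set to $1$, whose non-conic microsupport consists of Higgs fields with bounded Hitchin image and prescribed polar part. We show that their Hecke transforms are Stokes local systems along the curve, and that the Hecke functors extend to an action of the perfect complexes on the wild character stack of the dual group. In particular, an automorphic sheaf with scalar endomorphisms has a Langlands parameter which includes Stokes data. The main tools are a microlocal Hukuhara--Turrittin theorem and a two-sided estimate for the microsupport of a Hecke transform.
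\end{abstract}

\section{Introduction}
The Betti geometric Langlands correspondence, proposed by Ben-Zvi--Nadler \cite{BN}, compares sheaves on the moduli of $G$-bundles over a curve $X$ with coherent sheaves on the moduli of $\dG$-local systems. Its automorphic-to-Galois direction is the following theorem, which is also the starting point of the construction of the Langlands functor in \cite{GR}.
\begin{theorem}[Nadler--Yun \cite{NY}]
Over a field of characteristic zero, the Hecke functors on sheaves with nilpotent microsupport on $\Bun_G(X)$ extend to an action of $\Perf(\Loc_{\dG}(X))$.
\end{theorem}
With level structure, the same paper obtains an action of the stack of local systems on the open curve. This is not enough for wild ramification. There the parameter is an irregular connection, and its topological counterpart is a local system together with Stokes data. Such objects form the wild character stacks of Boalch and Boalch--Yamakawa \cite{Bo1,BY}, whose role in Langlands duality has been expected since Witten's work \cite{Wi}. For homogeneous singularities on $\mathbb{P}^1$, a precise conjecture is due to Bezrukavnikov--Boixeda Alvarez--McBreen--Yun \cite{BBMY}, who report a proof of a version of it in slope one. Jin--Yun \cite{JY} treat the affine Toda systems. To our knowledge, no spectral action was available for a general curve and a general irregular class.

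One obstacle is that Higgs fields with a prescribed nonzero polar part do not form a conic set, so they cannot be the microsupport of an ordinary sheaf. The irregular Riemann--Hilbert correspondence of D'Agnolo--Kashiwara \cite{DK} suggests using Tamarkin's sheaves \cite{Ta} instead; see also \cite{Sch}. Kuwagaki \cite{Ku} recast that correspondence in terms of sheaves over a Novikov ring whose parameter is set to $1$. He anticipated applications to geometric representation theory, and a non-conic microsupport for irregular objects. We combine these two suggestions.

Let $k$ be a field of characteristic zero. Let $G$ be a connected complex reductive group with coweight lattice $X_*$ and Weyl group $W$, and let $\dG$ be the split dual group over $k$. Let $X$ be a connected smooth projective complex curve, $S\subset X$ a nonempty finite set, and $U=X\setminus S$. Fix $n\geq1$ and write $\Bun$ for the stack of $G$-bundles trivialized along $nS$.

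An \emph{exponent} at $x\in S$ is an element of $\bigcup_m z^{-1/m}\bC[z^{-1/m}]$, where $z$ is a coordinate at $x$. An \emph{irregular class} $Q$ assigns to each $x\in S$ a homomorphism $Q_x$ from $X_*$ to the exponents, whose continuation around $x$ is $W$-conjugate to $Q_x$. It is \emph{untwisted} if only integral powers of $z$ occur. No genericity is assumed.

We call a Tamarkin sheaf on $\Bun$ \emph{$Q$-bounded} if the eigenvalues of the Higgs fields in its microsupport are uniformly bounded away from $S$ and uniformly of the form $dQ_x+O(|z|^{\epsilon-1})dz$ near $x$ (Definition~\ref{bounded}). Setting the Novikov parameter to $1$ in these sheaves gives the category $\Aut_Q$ of \emph{irregular automorphic sheaves}. Let $H_V$ be the Hecke functor of a representation $V$ of $\dG$, and let $\Lambda^f$ be the exponential sheaf of a function $f$.

\begin{theorem}\label{introStokes}
For $F\in\Aut_Q$, the transform $H_V(F)$ is a Stokes local system on $(X,S)$ with coefficients in $\Aut_Q$. That is, it is locally constant along $U$, and each direction $\theta$ at $x\in S$ lies in a sector over which
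\begin{equation}\label{introsplit}
H_V(F)\cong\bigoplus_q F_{\theta,q}\boxtimes\Lambda^{\Re q},\qquad F_{\theta,q}\in\Aut_Q .
\end{equation}
Here $q$ runs over the values of $Q_x$ on the weights of $V$.
\end{theorem}

Let $\Loc_Q$ be the derived stack of Stokes $\dG$-local systems of class $Q$. Each $V$ gives vector bundles $\cV_y$ and $\gr_{\theta,q}\cV$ on $\Loc_Q$. They are the fibre at $y\in U$ and the graded pieces of the Stokes filtration at $\theta$. Our main result is the following.

\begin{theorem}\label{intromain}
The tensor category $\Perf(\Loc_Q)$ acts on $\Aut_Q$, with the following properties.
\begin{enumerate}
\item The bundle $\cV_y$ acts by the Hecke functor $H_{V,y}$ at $y$.
\item The bundle $\gr_{\theta,q}\cV$ acts by $F\mapsto F_{\theta,q}$.
\item A thick subcategory which is stable under the Hecke functors at one point of $U$ is stable under the action.
\end{enumerate}
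\end{theorem}
Theorem~\ref{main} gives the full compatibility, including monodromy and Stokes matrices. The action yields the automorphic-to-Galois direction.

\begin{corollary}\label{parameter}
\begin{enumerate}
\item If $\Aut_Q\neq0$, then $\Loc_Q$ has a geometric point.
\item Let $k=\bC$ and let $F\in\Aut_Q$ satisfy $H^0\End(F)=\bC$. There is a Stokes $\dG$-local system $\rho_F$ over $\bC$, of class $Q$, such that every $f\in H^0(\Loc_Q,\cO)$ acts on $F$ by $f(\rho_F)$.
\end{enumerate}
\end{corollary}

We also show that a Hecke eigenproperty forces the microsupport into one Hitchin fibre (Proposition~\ref{eigen}). This produces objects on every curve.
\begin{theorem}\label{introEis}
If $Q$ is untwisted and $n$ exceeds its pole orders, then $\Aut_Q$ contains a nonzero Eisenstein series.
\end{theorem}
The Kloosterman sheaves give twisted examples. We do not prove a Langlands equivalence; Remark~\ref{final} lists what is left open.

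Several ideas in the proof are borrowed. The upper bound for the microsupport of a Hecke transform is the computation of \cite{NY}, applied to Higgs fields which need not be nilpotent. The lower bound is a non-conic counterpart of the theorem of Arinkin--Gaitsgory--Kazhdan--Raskin--Rozenblyum--Varshavsky \cite{AGKRRV} that Hecke-lisse sheaves are nilpotent, and it uses their choice of modification. The universal category of Hecke operators is also theirs. Our sectorial decomposition is modelled on the classical splitting of Stokes filtrations over wide sectors; see \cite{Sa,Bo2}.

The sections are arranged as follows. Section~2 recalls the microlocal tools. Section~3 defines Stokes local systems with coefficients in a category, and the stack $\Loc_Q$. Section~4 derives a sectorial decomposition from a microsupport condition. Section~5 proves the two bounds for Hecke transforms. Section~6 constructs the action, and Section~7 gives examples.

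\section{Non-conic microsupport}
This section fixes notation and states the results that we quote. Categories are $\infty$-categories, and ``tensor'' means $k$-linear symmetric monoidal.

\subsection{The Tamarkin category}
For a manifold $Y$, let $\Sh(Y)$ be the unbounded derived category of sheaves of $k$-vector spaces. It is self-dual as a presentable category, and $\Sh(Y\times Y')=\Sh(Y)\otimes\Sh(Y')$. We use the results of \cite{KS} on the microsupport $\MS$ for unbounded complexes, which is legitimate by \cite{RS}; see \cite[\S3]{Zh}.

Let $(t;\tau)$ be coordinates on $T^*\bR$. The Tamarkin category $\cT(Y)$ is the quotient of $\Sh(Y\times\bR)$ by the sheaves microsupported in $\{\tau\leq0\}$. It is a tensor category under convolution in $t$, written $\otimes$. With $\cT:=\cT(\mathrm{pt})$ one has $\cT(Y)=\cT\otimes\Sh(Y)$; see \cite{KSZ}. For a continuous real function $f$ put
\[
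\Lambda^f:=k_{\{t\geq f\}} .
\]
Then $\Lambda^f\otimes\Lambda^g=\Lambda^{f+g}$, the unit is $\Lambda^0$, and restriction gives a morphism $\Lambda^f\to\Lambda^g$ when $f\leq g$.

The \emph{non-conic microsupport} of $F\in\cT(Y)$ is
\[
\ms(F):=\{(y,\xi)\in T^*Y\mid (y,t;-\xi,1)\in\MS(F)\text{ for some }t\}.
\]
It is empty only if $F=0$. It satisfies the triangle inequality and is compatible with pull-back along submersions. For smooth $f$ we have $\ms(F\otimes\Lambda^f)=\ms(F)+df$. For $F\in\cT(Y\times O)$, we write $\ms_O(F)$ for the image of $\ms(F)$ in $T^*O$. On a complex manifold we identify a $(1,0)$-covector with its real part. All of this extends to smooth algebraic stacks by descent.

A \emph{$\cT$-module} is a presentable stable category $\cM$ with an action of $\cT$. We put $\cM(O):=\cM\otimes\Sh(O)$. For $F\in\cM(O)$ and $K\in\cT(O\times O')$ we put $F\circ K:=p_{2!}(p_1^*F\otimes K)\in\cM(O')$.

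\subsection{Reducing coefficients}
The formal colimit $\Lambda^\infty$ of the objects $\Lambda^c$, $c\to+\infty$, is an idempotent algebra in $\Ind(\cT)$, formed in a larger universe. For a $\cT$-module $\cM$, let $\cM_\red\subset\Ind(\cM)$ consist of the retracts of the objects $\Lambda^\infty\otimes F$ with $F\in\cM$. We write $F$ for $\Lambda^\infty\otimes F$, so that
\begin{equation}\label{redhom}
\Hom_{\cM_\red}(F,F')=\varinjlim_{c\to+\infty}\Hom_\cM(F,\Lambda^c\otimes F').
\end{equation}
This is the specialization of the Novikov parameter to $1$ used in \cite{Ku}, and $\Lambda^\infty$ is the object $k^E$ of \cite{DK}.

Every $\cT$-linear or $\cT$-bilinear functor descends to the reduced categories. In particular, if a commutative $\cT$-algebra $\cA$ acts on $\cM$, then $\cA_\red$ is a tensor category acting on $\cM_\red$. If $|f-g|\leq c$, the morphisms $\Lambda^f\to\Lambda^{g+c}\to\Lambda^{f+2c}\to\Lambda^{g+3c}$ show that $\Lambda^f\cong\Lambda^g$ after reduction.

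\subsection{Three microlocal tools}
\begin{proposition}[{\cite[\S6, Proposition 6.6]{KSZ}, see also \cite{Zh}}]\label{projector}
Let $\Omega\subset T^*O$ be closed. There is a kernel $\Pi_\Omega\in\cT(O\times O)$ with $\ms(\Pi_\Omega)\subset T^*O\times\Omega$, and a morphism to it from the identity kernel, with the following property. For every manifold $Y$ and $F\in\cT(Y\times O)$, one has $\ms_O(F)\subset\Omega$ if and only if $F\to F\circ\Pi_\Omega$ is an isomorphism.
\end{proposition}
In particular, the condition $\ms_O(F)\subset\Omega$ is preserved by colimits and by integral transforms in the variable $Y$.

\begin{proposition}[{\cite[\S3.1]{Ta}}]\label{fourier}
The functor $\widehat F\mapsto F=\widehat F\circ\Lambda^{\eta s}$ is an equivalence $\cT(Y\times\bR_\eta)\to\cT(Y\times\bR_s)$. For closed $I\subset\bR$, the object $\widehat F$ is supported in $Y\times I$ if and only if $\ms_\bR(F)\subset\{\eta\,ds\mid\eta\in I\}$.
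\end{proposition}
Tamarkin states this for $Y$ a point, and Proposition~\ref{projector} gives it for all $Y$.

\begin{lemma}\label{contact}
Let $Z\subset M\times M'$ be a submanifold, submersive over both factors. Put $\bL=\{(p,p')\mid(-p,p')\in T^*_Z(M\times M')\}$. Suppose that the projections of $\bL$ to $T^*M$ and $T^*M'$ are local diffeomorphisms at $(p,p')$. Then for all sufficiently small open neighborhoods $N,N'$ of the base points, and all $F\in\cT(N)$,
\[
p\in\ms(F)\ \Longrightarrow\ p'\in\ms\bigl(F\circ k_{Z\cap(N\times N')}\bigr).
\]
\end{lemma}
\begin{proof}
Both projections are injective on the fibres of $\bL\to Z$. Hence they are proper over a compact neighborhood $Z_0$ of the base point. If $Z_0$ is small, then $(p,p')$ is the only point of $\bL|_{Z_0}$ above $p$, and the only one above $p'$. Let $Z\cap(N\times N')\subset Z_0$. By properness, $p$ and $p'$ have arbitrarily small neighborhoods whose preimages in $\bL|_{N\times N'}$ coincide and project diffeomorphically. These are the hypotheses of the theorem on quantized contact transformations \cite[Theorem 7.2.1]{KS}, for the constant sheaf on the product of $Z\cap(N\times N')$ with the diagonal of $\bR$. It says that the transform is an equivalence between the microlocalized categories, so the microsupports correspond.
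\end{proof}

\section{Stokes local systems}
In this section we define Stokes local systems with coefficients in an additive category and embed them into Tamarkin sheaves.

\subsection{Morphisms between exponentials}
Let $\tX\supset U$ be the real oriented blow-up of $X$ along $S$. For $\theta\in\partial\tX$, let $\cI_\theta$ be the group of germs of exponents at $\theta$. Write $q\leq_\theta q'$ if $\Re(q-q')$ is bounded above near $\theta$. This is a partial order compatible with addition. For $\theta\in U$ we put $\cI_\theta=0$.

For a $\cT$-module $\cM$, let $\underline{\cM}$ be the sheaf of categories on $\tX$ associated with $O\mapsto\cM(O\cap U)_\red$.

\begin{lemma}\label{homs}
Let $A,A'\in\cM_\red$ and $q,q'\in\cI_\theta$. In the stalk $\underline{\cM}_\theta$,
\[
\Hom(A\otimes\Lambda^{\Re q},A'\otimes\Lambda^{\Re q'})=
\begin{cases}\Hom_{\cM_\red}(A,A')&\text{if }q\leq_\theta q',\\ 0&\text{otherwise.}\end{cases}
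\]
\end{lemma}
\begin{proof}
We may assume $A,A'\in\cM$. Let $h$ be an affine function on a convex open set $O\subset\bR^2$, with infimum $m$, and let $p\colon O\to\mathrm{pt}$. The stalk of $p_!\Lambda^{-h}$ at $t$ is $\Gamma_c(\{h\geq-t\},k)$. It is $k[-2]$ if this set is all of $O$, and zero otherwise. So $p_!\Lambda^{-h}=0$ if $m=-\infty$. If $m$ is finite, the morphism $\Lambda^{-h}\to\Lambda^{-m}$ induces $p_!\Lambda^{-h}[2]\cong\Lambda^{-m}$. Since $p_![2]$ is left adjoint to $p^*$, we get
\[
\Hom_{\cM(O)}(p^*A,\,p^*A'\otimes\Lambda^{h+c})=\Hom_\cM(A,A'\otimes\Lambda^{m+c}),
\]
where the right side is read as $0$ if $m=-\infty$.

Apply this to $h=\Re(q'-q)$ and use \eqref{redhom}. If $q=q'$, take small discs or sectors for $O$. If $q\neq q'$, then $w=q'-q$ is a coordinate on a narrow sector. The point $\theta$ has a basis of neighborhoods which meet $U$ in translated convex angles of the $w$-plane. On small such angles, $m$ is finite exactly when $q\leq_\theta q'$.
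\end{proof}

\subsection{Definition}
For $O\subset\tX$ open, let $\Exp(O)\subset\cT(O\cap U)_\red$ be the full subcategory of finite sums of objects $\Lambda^f$, where near each $\theta\in O$ the function $f$ differs from some $\Re q$, $q\in\cI_\theta$, by a bounded function. The $\Lambda^f$ are sheaves in degree zero, so $\Exp(O)$ is an ordinary tensor category.

For a $k$-linear additive category $\cB$, let $\cB\otimes\Exp(O)$ be the tensor product of additive categories. Its objects are finite sums of the $A\otimes\Lambda^f$, and its mapping spaces are the tensor products over $k$.

\begin{definition}
The category $\St(\cB)$ of \emph{Stokes local systems with coefficients in $\cB$} consists of the global sections of the sheaf of categories associated with $O\mapsto\cB\otimes\Exp(O)$.
\end{definition}
By Lemma~\ref{homs} for $\cM=\cT$, an object is glued from sums $\bigoplus A_q\otimes\Lambda^{\Re q}$ by matrices which are triangular for $\leq_\theta$. So for finite-dimensional vector spaces we recover the usual Stokes-filtered local systems \cite{Sa}. The category $\St(\cB)$ is functorial in $\cB$, and it is a tensor category if $\cB$ is. Keeping only the diagonal blocks defines a functor $\gr_\theta=(\gr_{\theta,q})_q$ to $\cI_\theta$-graded objects of $\cB$, compatible with tensor products.

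\begin{proposition}\label{embedding}
Let $\cB\subset\cM_\red$ be a full additive subcategory. The functor $\St(\cB)\to\underline{\cM}(\tX)$ is fully faithful. Its image consists of the objects which near each $\theta\in\tX$ are finite sums $\bigoplus A_q\otimes\Lambda^{\Re q}$ with $A_q\in\cB$. It is a tensor functor if $\cM$ is a commutative $\cT$-algebra and $\cB$ is a tensor subcategory.
\end{proposition}
\begin{proof}
The functor comes from the products $\cB\otimes\Exp(O)\to\cM(O\cap U)_\red$, which are tensor functors under the last assumption. It is fully faithful on stalks by Lemma~\ref{homs}. As $\tX$ has finite dimension, equivalences between sheaves of spaces are detected on stalks. Hence the functor is fully faithful on sections. A section which is locally in the image is then in the image by descent.
\end{proof}

\subsection{The wild character stack}
Let $\Rep$ be the category of finite-dimensional representations of $\dG$. We write $\wt V\subset X_*$ for the set of weights of $V$, and $V_\lambda$ for the irreducible representation with extremal weight $\lambda$. For a derived stack $\cY$, let $\Vect(\cY)$ be its category of vector bundles.

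A \emph{Stokes $\dG$-local system} over a connective commutative $k$-algebra $R$ is a tensor functor $\rho\colon\Rep\to\St(\Vect(\Spec R))$. Suppose that $R$ is an algebraically closed field. Then $\gr_\theta\rho$ is a fibre functor graded by the torsion-free group $\cI_\theta$. It is therefore given by a homomorphism $\nu_\theta\colon X_*\to\cI_\theta$, unique up to $W$, and $\gr_{\theta,q}\rho(V)\neq0$ exactly for $q\in\nu_\theta(\wt V)$.

\begin{definition}
The space $\Loc_Q(R)$ consists of the Stokes $\dG$-local systems over $R$ such that, at every geometric point of $\Spec R$ and every $\theta$ over $x\in S$, the homomorphism $\nu_\theta$ is $W$-conjugate to $Q_x$.
\end{definition}
This is the Tannakian and derived form of the wild character stack of \cite{Bo1,BY}; compare \cite{PT}. We only use its functor of points.

We will need a way to recognize the class. Fix a $W$-invariant positive definite rational form on $X_*$. Let $a,b$ be homomorphisms from $X_*$ to a $\bQ$-vector space. Write $a\preceq b$ if
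\[
a(\lambda)\in b(\wt V_\lambda)\quad\text{for every }\lambda\in X_*\text{ orthogonal to }\ker a .
\]
\begin{lemma}\label{lattice}
\begin{enumerate}
\item If $\lambda\perp\ker a$, then $\lambda$ is the only $\mu\in\wt V_\lambda$ with $a(\mu)=a(\lambda)$.
\item If $a\preceq b$ and $b\preceq a$, then $a$ and $b$ are $W$-conjugate.
\end{enumerate}
\end{lemma}
\begin{proof}
A weight $\mu$ of $V_\lambda$ satisfies $|\mu|\leq|\lambda|$, with equality only on $W\lambda$. In 1 we have $|\mu|^2=|\lambda|^2+|\mu-\lambda|^2$, which gives the claim.

For 2, extend $a$ and $b$ to $X_*\otimes\bQ$. The relation $a\preceq b$ implies that the image of $a$ lies in that of $b$, and that the quotient norms satisfy $|\cdot|_b\leq|\cdot|_a$ on it. By symmetry the images and the norms agree. For $\lambda\perp\ker a$, choose $\mu\in\wt V_\lambda$ with $a(\lambda)=b(\mu)$. Then
\[
|\lambda|=|a(\lambda)|_a=|b(\mu)|_b\leq|\mu|\leq|\lambda| ,
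\]
so $\mu\in W\lambda$ and $\mu\perp\ker b$. Thus $(\ker a)^\perp$ is covered by the finitely many subspaces $\{\lambda\mid a(\lambda)=b(w\lambda),\ w\lambda\perp\ker b\}$, $w\in W$, and it lies in one of them. For this $w$, comparing dimensions gives $w(\ker a)^\perp=(\ker b)^\perp$. Hence $w\ker a=\ker b$ and $a=b\circ w$.
\end{proof}

\section{Sectorial decomposition}
In this section we prove a Hukuhara--Turrittin theorem for sheaves. The manifold $Y$ is an arbitrary space of parameters, and no constructibility is assumed.

Let $\tD$ be the universal cover of a punctured disc with coordinate $z$. Fix $c>0$ and $0<\epsilon\leq1$. The \emph{tube} of an exponent $q$ is
\[
\Theta_q:=\{(z,\xi)\in T^*\tD\mid |\xi-dq|\leq c|z|^{\epsilon-1}\},\qquad |dz|=1 .
\]
The tubes of distinct exponents are disjoint for small $|z|$.

\begin{theorem}\label{HT}
Let $\Phi$ be a finite set of exponents, and let $F\in\cT(Y\times\tD)$ satisfy $\ms_{\tD}(F)\subset\bigcup_{q\in\Phi}\Theta_q$. Over every sufficiently small sector $O$ around a given direction:
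\begin{enumerate}
\item $F\cong\bigoplus_{q\in\Phi}F_q$ in $\cT(Y\times O)$, with $\ms_O(F_q)\subset\Theta_q$;
\item for $y_0\in O$, one has $F_q\cong F_q|_{y_0}\boxtimes\Lambda^{\Re q}$ in $\cT(Y\times O)_\red$.
\end{enumerate}
\end{theorem}
The first decomposition holds before reduction. This will matter in Proposition~\ref{rank}. We start with the case of a bounded microsupport.

\begin{lemma}\label{lipschitz}
Let $O\subset\bC$ be bounded, convex and open, and let $y_0\in O$. If $F\in\cT(Y\times O)$ and $\ms_O(F)$ is bounded, then $F\cong F|_{y_0}\boxtimes\Lambda^0$ in $\cT(Y\times O)_\red$.
\end{lemma}
\begin{proof}
Choose a smooth $\chi\colon\bR\to[0,1]$ with bounded derivative, $\chi(0)=0$ and $\chi(1)=1$. Let $F'$ be the pull-back of $F$ along the submersion
\[
O\times O\times\bR\to O,\qquad (y,y',s)\mapsto(1-\chi(s))y+\chi(s)y' .
\]
The $ds$-component of $\ms(F')$ is bounded. By Proposition~\ref{fourier}, $F'=\widehat F\circ\Lambda^{\eta s}$ with $\widehat F$ supported over a compact interval of $\bR_\eta$. Therefore $F'|_{s=0}=\widehat F\circ\Lambda^0$ and $F'|_{s=1}=\widehat F\circ\Lambda^f$, where $f$ is any bounded continuous function equal to $\eta$ on that interval. These objects are isomorphic after reduction. Now restrict to $y'=y_0$.
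\end{proof}

\begin{proof}[Proof of Theorem~\ref{HT}]
We prove 1 by induction on $|\Phi|$, shrinking the disc when needed. The case $|\Phi|\leq1$ is trivial. Otherwise, after tensoring with some $\Lambda^{-\Re q}$, we may assume $0\in\Phi$. Let $\kappa>0$ be the largest pole order in $\Phi$. Let $\alpha_1,\dots,\alpha_m$ be the distinct coefficients of $z^{-\kappa}$ that occur, so that $m\geq2$. They divide $\Phi$ into subsets $\Phi_j$. Put $\Theta^j=\bigcup_{q\in\Phi_j}\Theta_q$.

The coordinate $w=z^{-\kappa}$ identifies $\tD$ with the universal cover of the exterior of a disc. On $\Theta^j$ we have $\xi/dw\to\alpha_j$ uniformly as $|w|\to\infty$. Choose angles $\vartheta_l=\vartheta_0+2\pi l/3$, $l\in\bZ$, such that for each $l$ the numbers $\Re(ie^{i\vartheta_l}\alpha_j)$ are distinct. Consider the half-planes
\[
D_l=\{w=e^{i\vartheta_l}(s'+is)\mid s'>r,\ s\in\bR\},\qquad |\arg w-\vartheta_l|<\pi/2 .
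\]
For $r$ large, independently of $l$, the $ds$-components of the sets $\Theta^j$ over $D_l$ lie in disjoint compact intervals. Apply Proposition~\ref{fourier} in the variable $s$ and decompose $\widehat F$ according to its support. We obtain
\[
F|_{D_l}=\bigoplus_jF_{l,j},\qquad \ms_{D_l}(F_{l,j})\subset\Theta^j .
\]

Over $D_l\cap D_{l+1}$, consider the composite $F_{l,j}\to F\to F_{l+1,j}$. Its cone is microsupported over $\Theta^j$, as its source and target are. It is also microsupported over $\bigcup_{j'\neq j}\Theta^{j'}$, as the cones of the two arrows are. So the composite is an isomorphism.

Only consecutive $D_l$ meet, and their union contains $\{|w|>2r\}$. Hence for each $j$ the $F_{l,j}$ glue to an object over the universal cover of a smaller punctured disc, with microsupport over $\Theta^j$. The induction hypothesis applies to it. Every small sector lies in some $D_l$, and 1 follows.

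For 2, use the coordinate $\zeta=z^\epsilon$. A small sector is bounded and convex in this coordinate, and $|\xi/d\zeta|\leq c/\epsilon$ on $\ms_O(F_q\otimes\Lambda^{-\Re q})$. So Lemma~\ref{lipschitz} applies.
\end{proof}

\section{Microsupport of Hecke transforms}
In this section $F$ is an arbitrary object of $\cT(\Bun)$. We bound $\ms(H_VF)$ from above and from below.

\subsection{Hecke correspondences}
By Serre duality, a covector at $P\in\Bun$ is a Higgs field $\varphi\in H^0(X,\ad^*P\otimes\Omega_X(nS))$. We identify $\fg^*$ with $\fg$ by an invariant form. An \emph{eigenvalue} of $\varphi$ at $y\in U$ is an element
\[
a\in\mathfrak{t}^*\otimes T_y^*X=\Hom(X_*,T_y^*X)
\]
conjugate to the semisimple part of $\varphi(y)$. The eigenvalues form a $W$-orbit.

Let $\Hk$ classify tuples $(P,P',y,\beta)$, where $y\in U$ and $\beta\colon P'\to P$ is an isomorphism over $X\setminus\{y\}$ respecting the level structures. Let $s$ be a coordinate vanishing at $y$. The stratum $\Hk^\mu$ is the locus where $\beta=s^\mu$ in suitable trivializations near $y$. Geometric Satake \cite{MV} attaches to $V\in\Rep$ a complex $K_V$ supported on the $\Hk^\mu$ with $\mu\in\wt V$. The Hecke functor
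\[
H_V\colon\cT(\Bun)\to\cT(\Bun\times U)
\]
pulls back along $P$, tensors with $K_V$ and pushes forward along $(P',y)$. Its restriction to $y$ is $H_{V,y}$.

The statements of this section are local on $\Bun$. They are also unchanged when $n$ is increased, since the forgetful map is smooth and surjective and its pull-back commutes with $H_V$. Take a bounded family of bundles and a faithful representation of $G$. For large $n$, a homomorphism of the associated vector bundles which vanishes along $nS$ and has a pole of bounded order at $y$ is zero. So for large $n$ the family is parametrized by a manifold, and the support of $K_V$ is embedded by $(P,P',y)$.

We may therefore write $H_V(F)=F\circ K_V$ for a constructible kernel on a product of manifolds $M\times M'\times U$, with support proper over $M'\times U$. Each $\Hk^\mu$ is submersive over $M\times U$ and over $M'\times U$. These strata form a Whitney stratification, because locally they are the products of a manifold with the orbits in a Schubert variety. So $\MS(K_V)$ lies in the union of their conormal bundles.

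There is an overall sign in Serre duality. We choose it so that the formula in the next lemma holds as written.

\begin{lemma}\label{conormal}
A covector $(-\varphi,\varphi',\xi)$ at $(P,P',y,\beta)\in\Hk^\mu$ is conormal to $\Hk^\mu$ if and only if $\beta$ carries $\varphi'$ to $\varphi$ and $\xi=\langle\varphi'(y),\mu\rangle$, computed in trivializations where $\beta=s^\mu$. In that case $\xi=a(\mu)$ for an eigenvalue $a$ of $\varphi$ at $y$.
\end{lemma}
\begin{proof}
For fixed $y$, the tangent space of $\Hk^\mu$ is $H^1(X,\mathfrak{a}(-nS))$ with $\mathfrak{a}=\ad P\cap\ad P'$. Its dual is $H^0(X,\mathfrak{a}^*\otimes\Omega_X(nS))$, and the two spaces of Higgs fields map to it by the inclusions. This gives the first condition.

For the remaining direction, fix $P$ and glue $P'$ by $(s-s_0)^\mu$. Up to sign, the derivative at $s_0=0$ is the class of the polar part $\mu/s$. Its pairing with $\varphi'$ is the residue of $\langle\varphi',\mu\rangle/s$. This gives the second condition.

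Since $\Ad(s^\mu)\varphi'$ is regular, $\varphi'(y)$ lies in the parabolic subalgebra defined by $\mu$. The element $\mu$ is central in the Levi subalgebra. So the pairing depends only on the semisimple part of the Levi component of $\varphi'(y)$, up to conjugacy in the Levi subgroup. This semisimple part is conjugate there to an eigenvalue of $\varphi'$. Finally, $\varphi$ and $\varphi'$ have the same eigenvalues, since their invariants agree away from $y$.
\end{proof}

\subsection{The two bounds}
\begin{proposition}\label{upper}
Let $(P',\varphi';y,\xi)\in\ms(H_VF)$. There are $\mu\in\wt V$ and $(P,\varphi)\in\ms(F)$ such that $(-\varphi,\varphi',\xi)$ is conormal to $\Hk^\mu$. In particular $\varphi'$ and $\varphi$ have the same eigenvalues, and $\xi=a(\mu)$ for one of those at $y$.
\end{proposition}
\begin{proof}
Represent $F$ by a sheaf on $M\times\bR$ and treat $t$ as a parameter. The strata are submersive over $M$, so the tensor product with $K_V$ is non-characteristic. The push-forward is proper. The claim follows from \cite[Propositions 5.4.4 and 5.4.14]{KS} and Lemma~\ref{conormal}.
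\end{proof}
The proof applies to all covectors of $\MS$, including those with $\tau=0$. As $\varphi'=0$ forces $\xi=0$, restriction to a point $y$ is non-characteristic for $F\circ K_V$.

\begin{proposition}\label{lower}
Let $(P,\varphi)\in\ms(F)$, and let $a$ be an eigenvalue of $\varphi$ at $y$. Suppose that $\lambda$ is the only $\mu\in\wt V_\lambda$ with $a(\mu)=a(\lambda)$. Then $(y,a(\lambda))\in\ms_U(H_{V_\lambda}F)$.
\end{proposition}
\begin{proof}
Put $V=V_\lambda$, $\cO=\bC[[s]]$ and $\cK=\bC((s))$, and trivialize $\Omega_X$ near $y$ by $ds$. Let $L\subset G$ be the centralizer of $a$. Its Weyl group fixes $a$, so by hypothesis it fixes $\lambda$. Thus $\lambda$ is central in $L$.

Conjugate $\varphi(y)$ so that its semisimple part is $a$. Then $\ad\varphi(y)$ is invertible on $\fg/\fl$, so the map $G\times\fl\to\fg$ is smooth at $(1,\varphi(y))$. Hence we can trivialize $P$ so that $\varphi\in\fl(\cO)$ and $\varphi(y)-a$ is nilpotent. Let $P'$ be the modification with $\beta=s^\lambda$. It carries a Higgs field $\varphi'$ given by the same element of $\fl(\cO)$. By Lemma~\ref{conormal}, $(-\varphi,\varphi',a(\lambda))$ is conormal to $\Hk^\lambda$.

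\emph{Step 1. If $(-\varphi_1,\varphi',a(\lambda))$ is conormal to a stratum of the support of $K_V$ at $(P_1,P',y)$, then $P_1=P$.}

The modification $P_1$ of $P'$ is a point $gG(\cO)$ with $\Ad(g^{-1})\varphi'\in\fg(\cO)$. As in \cite{KL}, we can take $g\in L(\cK)$. Indeed, let $L^+$ be the unipotent radical of a parabolic with Levi subgroup $L$, and write $g=lv$ with $l\in L(\cK)$ and $v\in L^+(\cK)$. The Levi component $\psi=\Ad(l^{-1})\varphi'$ lies in $\fl(\cO)$. The determinant of $\ad\psi$ on $\fl^+$ equals that of $\ad\varphi'$, which is a unit. So $v\mapsto\Ad(v^{-1})\psi$ is an isomorphism of $\cO$-schemes $L^+\to\psi+\fl^+$, and $v\in L^+(\cO)$.

By the Cartan decomposition of $L$, we may thus take $g\in L(\cO)s^{-\mu}$ with $\mu\in\wt V$. Change the trivialization of $P'$ by the element of $L(\cO)$. Then $\varphi'(y)-a$ is still nilpotent, and it lies in the parabolic subalgebra of $\mu$. So it pairs to zero with $\mu$, and Lemma~\ref{conormal} gives $a(\lambda)=a(\mu)$. Hence $\mu=\lambda$. As $\lambda$ is central in $L$, we get $P_1=P$.

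\emph{Step 2. The fibre $Z$ of $\Hk^\lambda$ over $y$ satisfies the hypotheses of Lemma~\ref{contact} at $(\varphi,\varphi')$.}

The fibre of $\bL\to T^*M'$ over $\varphi'$ is the scheme of points $gG(\cO)$ in the $G(\cO)$-orbit of $s^{-\lambda}$ with $\Ad(g^{-1})\varphi'\in\fg(\cO)$. Its tangent space at $s^{-\lambda}$ is the kernel of $\ad\varphi'$ on the tangent space of the orbit. Since $\lambda$ is central in $L$, the latter space lies in
\[
\fl^\perp(\cK)/\Ad(s^{-\lambda})\fl^\perp(\cO).
\]
The operator $\ad\varphi'$ preserves this lattice and has unit determinant, so it is injective on the quotient. Thus the projection is an immersion between manifolds of the same dimension. The other projection is treated in the same way.

\emph{Step 3.} Choose $N\ni P$ and $N'\ni P'$ as in Lemma~\ref{contact}. The stratum $\Hk^\lambda$ is open in the support of $K_V$. So we may assume that this support meets $\overline N\times N'\times\{y\}$ only in $Z$, where $K_V$ is a shifted constant sheaf. By Step~2, we may also assume that $(P,\varphi)$ is the only covector over $\overline N$ related to $(P',\varphi')$ by $\bL$.

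Let $F_N$ be the extension by zero of $F|_N$. Lemma~\ref{contact} gives $(P',\varphi')\in\ms(H_{V,y}F_N)$. Restriction to $y$ is non-characteristic, so $(P',\varphi';y,\xi)\in\ms(H_VF_N)$ for some $\xi$. Proposition~\ref{upper} and the choice of $N$ force $\xi=a(\lambda)$. By Step~1 and Proposition~\ref{upper}, this covector is not in $\ms(H_VF_{M\setminus N})$. The triangle $F_N\to F\to F_{M\setminus N}$ shows that it lies in $\ms(H_VF)$.
\end{proof}

\section{The spectral action}
In this section we prove Theorems~\ref{introStokes} and~\ref{intromain}. We apply the sectorial decomposition to a universal Hecke operator, so that all compatibilities with tensor products come for free.

\subsection{The automorphic category}
Fix disjoint closed coordinate discs $\{|z|\leq1\}$ around the points of $S$, and a Hermitian metric on $X$ with $|dz|=1$ on them.

\begin{definition}\label{bounded}
For $C\geq1$, let $Z_C\subset T^*\Bun$ be the closed set of Higgs fields whose eigenvalues $a$ at every $y\in U$ satisfy
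\begin{enumerate}
\item $|a|\leq C$ if $y$ is outside the discs;
\item $\operatorname{dist}\bigl(a,W\cdot dQ_x(y)\bigr)\leq C|z(y)|^{1/C-1}$ if $y$ is in the disc around $x$.
\end{enumerate}
Let $\cC_C\subset\cT(\Bun)$ be the full subcategory of those $F$ with $\ms(F)\subset Z_C$. An object is \emph{$Q$-bounded} if it lies in some $\cC_C$. We set
\[
\Aut_Q:=\bigcup_C(\cC_C)_\red\ \subset\ \cT(\Bun)_\red .
\]
\end{definition}
If $Q=0$, a sheaf $F$ with nilpotent microsupport gives the $Q$-bounded object $F\boxtimes k_{[0,\infty)}$. So the definition extends the one in \cite{NY}.

\subsection{The universal Hecke operator}
We use the Hecke action in the following standard form.
\begin{proposition}[{\cite[\S8.2 and Remark 11.1.10]{AGKRRV}, \cite[\S3.2]{GR}}]\label{Ran}
There is a universal presentable tensor category $\cR$ equipped with a tensor functor $E\colon\Rep\to\cR\otimes\Sh(U)$, $V\mapsto E_V$. It acts on $\Sh(\Bun)$, and $E_V*F=H_V(F)$.
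\end{proposition}
The references take $S=\varnothing$. The construction involves only the local Hecke stacks over powers of $U$, so a level structure at $S$ does not affect it. By extension of scalars, $\cR\otimes\cT$ acts on $\cT(\Bun)$.

Fix $C$ and write $\cC=\cC_C$. This is a $\cT$-module by Proposition~\ref{projector}.

\begin{lemma}
The action of $\cR\otimes\cT$ preserves $\cC$.
\end{lemma}
\begin{proof}
By the universal property and the self-duality of $\Sh(U)$, the category $\cR$ is generated under colimits and tensor products by the objects $E_V\circ K$ with $K\in\Sh(U)$. Such an object sends $F$ to $H_V(F)\circ K$. For $F\in\cC$, Proposition~\ref{upper} gives $\ms(H_VF)\subset Z_C\times T^*U$. By Proposition~\ref{projector}, applied on charts of $\Bun$, this condition survives an integral transform in the variable $U$.
\end{proof}

The objects of $\cR\otimes\cT$ which act by zero on $\cC$ form a presentable tensor ideal. Let $\cA$ be the quotient by it. It is a commutative $\cT$-algebra acting on $\cC$, and
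\begin{equation}\label{faithful}
\text{an object of $\cA$ which acts by zero on $\cC$ is zero.}
\end{equation}
From now on $E_V$ denotes the image of the universal object in $\cA(U)$.

\begin{proposition}\label{universal}
Let $V\in\Rep$.
\begin{enumerate}
\item Each $y_0\in U$ has a neighborhood $O$ such that $E_V\cong E_V|_{y_0}\otimes\Lambda^0$ in $\cA(O)_\red$.
\item Each $\theta$ over $x\in S$ lies in a sector $O$ over which $E_V=\bigoplus_qE_{V,q}$ in $\cA(O)$, with $q\in Q_x(\wt V)$. For $y_0\in O$, one has $E_{V,q}\cong E_{V,q}|_{y_0}\otimes\Lambda^{\Re q}$ in $\cA(O)_\red$.
\item In 2, one has $\ms_O(E_{V,q}*F)\subset\Theta_q$ for all $F\in\cC$. Here the tubes have $\epsilon=1/C$ and $c=C\max_{\mu\in\wt V}(1+|\mu|)$, and they are disjoint over $O$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Omega\subset T^*U$ be the closure of the set of all $(y,a(\mu))$, where $\mu\in\wt V$ and $a$ is an eigenvalue at $y$ of an element of $Z_C$. It is locally bounded over $U$. Over the disc around $x$, it lies in the union of the tubes $\Theta_q$.

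For $F\in\cC$, Proposition~\ref{upper} gives $\ms_U(H_VF)\subset\Omega$. By Proposition~\ref{projector}, the cone $J$ of $E_V\to E_V\circ\Pi_\Omega$ satisfies $J*F=0$. By \eqref{faithful}, $J\circ K=0$ for every $K\in\Sh(U)$. Since $\Sh(U)$ is self-dual, $J=0$. Thus
\[
E_V\cong E_V\circ\Pi_\Omega .
\]
Apply Lemma~\ref{lipschitz} and Theorem~\ref{HT} to $\Pi_\Omega\in\cT(U\times U)$, with the first factor as the space of parameters. Then apply the functor $E_V\circ(-)\colon\cT(U\times O)\to\cA(O)$, which is $\cT(O)$-linear and compatible with restriction in $O$. This gives 1 and 2.

In 2, we have $E_{V,q}=E_V\circ\Pi_q$ for a summand $\Pi_q$ with $\ms_O(\Pi_q)\subset\Theta_q$. So $E_{V,q}*F=H_V(F)\circ\Pi_q$, and 3 follows from Proposition~\ref{projector}.
\end{proof}

So far some summands could vanish, and the class of $E$ could be smaller than $Q$. The lower bound excludes this. Each $E_{V,q}$ is dualizable, being a summand of $E_V$. Since $O$ is contractible, its categorical dimension is an element of the commutative ring $H^0\End(1_\cA)$.

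\begin{proposition}\label{rank}
Let $\lambda\perp\ker Q_x$, $V=V_\lambda$ and $q=Q_x(\lambda)$. The dimension $d$ of $E_{V,q}$ is invertible.
\end{proposition}
\begin{proof}
Let $m=\dim V$. The antisymmetrizer vanishes on $E_V^{\otimes(m+1)}$, hence on $E_{V,q}^{\otimes(m+1)}$. Its partial trace over $m$ factors is $(d-1)\cdots(d-m)/(m+1)!$ times the identity of $E_{V,q}$. So
\[
e:=\prod_{i=1}^m(1-d/i)
\]
acts by zero on $E_{V,q}$. Taking the trace gives $ed=0$. Since $e\equiv1$ modulo $d$, the element $e$ is an idempotent, and it suffices to prove $e=0$.

Let $1_e$ be the summand of $1_\cA$ cut out by $e$. Let $F\in\cC$ and $F_0=1_e*F$. Then $E_{V,q}*F_0=0$. By Proposition~\ref{universal}, $\ms_O(H_VF_0)$ does not meet $\Theta_q$.

Suppose that $(P,\varphi)\in\ms(F_0)$. Take $y\in O$, and an eigenvalue $a$ of $\varphi$ at $y$ with $|a-dQ_x(y)|\leq C|z|^{1/C-1}$. Then $(y,a(\mu))\in\Theta_{Q_x(\mu)}$ for each $\mu\in\wt V$. The tubes are disjoint, so $a(\mu)=a(\lambda)$ implies $Q_x(\mu)=q$. By Lemma~\ref{lattice} it implies $\mu=\lambda$. Proposition~\ref{lower} now puts the point $(y,a(\lambda))$ of $\Theta_q$ in $\ms_O(H_VF_0)$, a contradiction.

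Hence $F_0=0$ for every $F$, and $1_e=0$ by \eqref{faithful}.
\end{proof}

\subsection{Construction of the action}
Fix $y_*\in U$, and let $\omega\colon\Rep\to\cA_\red$ be the tensor functor $V\mapsto E_V|_{y_*}$. Let $\cB\subset\cA_\red$ be the full subcategory of retracts of the objects $\omega(V)$. It is an additive tensor subcategory.

\begin{lemma}\label{affine}
There are a derived stack $\cY=\Spec R/\dG$ with $R$ connective, a tensor functor $\cB\to\Vect(\cY)$, and an exact tensor functor $\Perf(\cY)\to\cA_\red$, whose composite is the inclusion of $\cB$. The image of the second functor lies in the thick subcategory $\cA_0$ generated by $\cB$.
\end{lemma}
\begin{proof}
Extend $\omega$ to a colimit-preserving tensor functor $\QCoh(B\dG)\to\Ind(\cA_0)$. It sends dualizable compact generators to compact generators. So its right adjoint is conservative, preserves colimits and satisfies the projection formula. By the Barr--Beck--Lurie theorem, $\Ind(\cA_0)$ is the category of modules over a commutative algebra $R'$ in $\QCoh(B\dG)$.

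Let $R\to R'$ be the connective cover. Base change gives the functor $\Perf(\Spec R/\dG)\to\cA_0$. Taking $\dG$-invariants is exact, so the mapping space from $R\otimes V$ to $R\otimes V'$ is unchanged when $R$ is replaced by $R'$. Hence the functor identifies the retracts of the bundles $R\otimes V$ with $\cB$.
\end{proof}

Through this functor, $\Perf(\cY)$ acts on $\cC_\red$.

\begin{theorem}\label{main}
There is a tensor functor $\rho\colon\Rep\to\St(\Vect(\cY))$ which has class $Q$ at every geometric point of $\cY$. For $F\in\cC_\red$, the transform $H_V(F)$ belongs to $\St(\cC_\red)$, and there is an isomorphism of Stokes local systems
\[
\rho(V)*F\cong H_V(F),
\]
natural in $V$ and $F$.
\end{theorem}
\begin{proof}
Since $U$ is connected, part 1 of Proposition~\ref{universal} gives $E_V|_y\cong\omega(V)$ in $\cA_\red$ for every $y\in U$. So the coefficients $E_{V,q}|_{y_0}$ in part 2 belong to $\cB$. By Proposition~\ref{embedding}, the tensor functor
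\[
\Rep\xrightarrow{\ E\ }\cA(U)\longrightarrow\underline{\cA}(\tX)
\]
factors through the full tensor subcategory $\St(\cB)$. Let $\rho$ be its composite with $\St(\cB)\to\St(\Vect(\cY))$. The assertions about $H_V(F)$ follow from Lemma~\ref{affine} and the identity $E_V*F=H_V(F)$.

Let $\nu=\nu_\theta$ be the class of $\rho$ at a geometric point of $\cY$. The bundle $\gr_{\theta,q}\rho(V)$ is the image of $E_{V,q}|_{y_0}$ if $q\in Q_x(\wt V)$, and is zero otherwise. So $\nu(\wt V)\subset Q_x(\wt V)$ for all $V$, and $\nu\preceq Q_x$.

Let $\lambda\perp\ker Q_x$. By Proposition~\ref{rank}, the bundle $\gr_{\theta,Q_x(\lambda)}\rho(V_\lambda)$ has invertible dimension, so its fibres are nonzero. This means $Q_x(\lambda)\in\nu(\wt V_\lambda)$. Thus $Q_x\preceq\nu$. By Lemma~\ref{lattice}, $\nu$ is conjugate to $Q_x$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{introStokes} and~\ref{intromain}]
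Theorem~\ref{introStokes} is part of Theorem~\ref{main}. Pulling $\rho$ back to affine derived schemes over $\cY$ defines a morphism $\cY\to\Loc_Q$. We obtain tensor functors
\begin{equation}\label{action}
\Perf(\Loc_Q)\to\Perf(\cY)\to\cA_\red ,
\end{equation}
and so an action on $\cC_\red$. The bundles $\cV_y$ and $\gr_{\theta,q}\cV$ pull back to the fibre and the graded pieces of $\rho(V)$. This gives 1 and 2. Part 3 holds because \eqref{action} lands in the thick subcategory generated by the objects $\omega(V)$, which are isomorphic to $E_V|_y$ for any $y$.

It remains to let $C$ run over the positive integers. For $C\leq C'$, the category $\cA_C$ is a quotient of $\cA_{C'}$, compatibly with $E$, and the inclusion $\cC_C\subset\cC_{C'}$ is $\cA_{C'}$-linear. The constructions of $\cB$, $R$ and $\rho$ are functorial in the pair $(\cA,E)$. So the functors \eqref{action} define a tensor functor to $\varprojlim_C(\cA_C)_\red$, and this limit acts on the union $\Aut_Q$.
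\end{proof}

\begin{proof}[Proof of Corollary~\ref{parameter}]
If $\cC_\red\neq0$, then $H^0R\neq0$. So $\cY$ has a geometric point, which proves 1.

In 2, choose $C$ with $F\in\cC_\red$. The character by which $H^0(\Loc_Q,\cO)$ acts on $F$ factors through a character of $(H^0R)^{\dG}$. By the Reynolds operator, its kernel generates a proper ideal of $H^0R$. So the character is evaluation at a point of $\Loc_Q$ over an algebraically closed extension of $\bC$.

A Stokes $\dG$-local system is described by countably many scalars. Hence this point is defined over a countably generated subalgebra $R_0$ of the extension. The ranks of the graded pieces are constant on $\Spec R_0$, so the class is $Q$ everywhere by Lemma~\ref{lattice}. Every $f\in H^0(\Loc_Q,\cO)$ pulls back to a constant in $R_0$. By the Nullstellensatz for countably generated algebras, $R_0$ has a $\bC$-point, and we take its image for $\rho_F$.
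\end{proof}

\section{Examples}
In this section we show that the Hecke eigenproperty implies the microlocal condition, and we exhibit nonzero objects of $\Aut_Q$.

\subsection{Eigensheaves}
Let $V(\mu)$ denote a weight space of $V$.
\begin{proposition}\label{eigen}
Let $O\subset U$ be open, and let $u_\mu\colon O\to\bR$ be smooth functions, additive in $\mu\in X_*$. Let $F\in\cT(\Bun)$. Suppose that each $H_V(F)|_O$ has a finite filtration whose graded pieces are shifts of $V(\mu)\otimes F\boxtimes\Lambda^{u_\mu}$, one for each $\mu\in\wt V$. Then for all $(P,\varphi)\in\ms(F)$ and $y\in O$, the homomorphism $b\colon\mu\mapsto du_\mu(y)$ is an eigenvalue of $\varphi$ at $y$.
\end{proposition}
\begin{proof}
Let $a$ be an eigenvalue. For $\lambda\perp\ker a$, Lemma~\ref{lattice} and Proposition~\ref{lower} give $(y,a(\lambda))\in\ms_U(H_{V_\lambda}F)$. The filtration then gives $a(\lambda)\in b(\wt V_\lambda)$. So $a\preceq b$.

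For $\lambda\perp\ker b$, the covector $(P,\varphi;y,b(\lambda))$ lies in the microsupport of exactly one graded piece of $H_{V_\lambda}(F)$, by Lemma~\ref{lattice}. So it lies in $\ms(H_{V_\lambda}F)$. Proposition~\ref{upper} gives $b(\lambda)\in a(\wt V_\lambda)$. Thus $b\preceq a$, and Lemma~\ref{lattice} applies.
\end{proof}

\subsection{Eisenstein series}
\begin{proof}[Proof of Theorem~\ref{introEis}]
For $\mu\in X_*$, there is a unique differential $\gamma_\mu\in H^0(X,\Omega_X(nS))$ with polar parts $dQ_x(\mu)$ and purely imaginary periods. Let $u_\mu\colon U\to\bR$ be the real part of its integral from $y_*$. Let $T\subset B\subset G$ be a maximal torus and a Borel subgroup, and give all bundles a level structure along $nS$. Then $\Bun_T=X_*\otimes\operatorname{Pic}(X,nS)$. By Abel's theorem for generalized Jacobians \cite[Chapter V]{Se}, there is a continuous homomorphism $f\colon\Bun_T\to\bR$ with $f(\mu\otimes\cO(y))=u_\mu(y)$. Put
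\[
\Eis:=p_!\pi^*\Lambda^f,\qquad \Bun\xleftarrow{\ p\ }\Bun_B\xrightarrow{\ \pi\ }\Bun_T .
\]

We compute its Hecke transforms by the usual method; compare \cite{BG}. By base change, $H_V(\Eis)$ is a direct image from $\Bun_B\times_\Bun\Hk$. A $B$-reduction of $P$ extends uniquely to $P'$, and the induced $T$-bundles satisfy $P_T=P'_T(\mu y)$ for some $\mu$. This divides the fibre product into locally closed pieces, finitely many of which meet the support of $K_V$.

The piece of $\mu$ maps to $\Bun_B\times U$ by $(P'_B,y)$, and the fibres are semi-infinite orbits. By \cite[Theorems 3.5 and 3.6]{MV}, the direct image of $K_V$ with compact supports is a shift of $V(\mu)$. It is constant because the structure group of the fibration is connected. On this piece $f(P_T)=f(P'_T)+u_\mu(y)$. So $H_V(\Eis)$ has a filtration with graded pieces $V(\mu)\otimes\Eis\boxtimes\Lambda^{u_\mu}$, up to shifts.

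By Proposition~\ref{eigen}, every Higgs field in $\ms(\Eis)$ has the eigenvalue $\mu\mapsto\gamma_\mu(y)$ at every $y\in U$. Since $\gamma_\mu-dQ_x(\mu)$ is holomorphic at $x$, the object $\Eis$ is $Q$-bounded.

Finally, let $P$ be induced from a $T$-bundle of strictly dominant degree. It has only one $B$-reduction of that degree, namely its canonical reduction \cite{Be}. So the stalk of $\Eis$ at $P$ has some $\Lambda^c$ as a direct summand, and $\Eis$ is nonzero after reduction.
\end{proof}

\subsection{A twisted class}
\begin{example}
Let $G$ be simple and simply connected with Coxeter number $h$. Let $X=\mathbb{P}^1$ with affine coordinate $w$, and $S=\{0,\infty\}$. Following Heinloth--Ng\^o--Yun \cite{HNY}, consider bundles with opposite Iwahori level at $0$ and level $I(2)$ at $\infty$, where $I\supset I(1)\supset I(2)$ is the Moy--Prasad filtration of the Iwahori subgroup. Let $j$ be the embedding of the big cell $I(1)/I(2)$, and let $\psi$ be a generic linear form on it. Let $F$ be the pull-back of $j_!\Lambda^{\Re\psi}$ to $\Bun$, with $n=2$. It is nonzero after reduction.

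By equivariance, every $\varphi\in\ms(F)$ has moment $\psi$ for the action of $I(1)/I(2)$. It also has a simple pole with nilpotent residue at $0$. So a basic invariant of degree $d$ takes on $\varphi$ the value $g(w)(dw/w)^d$, where $g$ is a polynomial of degree at most $d/h$ with $g(0)=0$. Thus $g=0$ for $d<h$. For $d=h$, it is a nonzero multiple of $w$ determined by $\psi$.

The eigenvalues of $\varphi$ are therefore the conjugates of $a\,w^{1/h}dw/w$ for a fixed nonzero $a\in\mathfrak{t}^*$. Hence $F$ is $Q$-bounded for $Q_0=0$ and $Q_\infty=h\,a\,w^{1/h}$, the class of slope $1/h$ of the Kloosterman connection.
\end{example}

\begin{remark}\label{final}
We have imposed no finiteness condition in the variable $t$. Already for the trivial group, $\Aut_Q=\cT_\red$ is larger than $\Perf(k)$. An equivalence with coherent sheaves on $\Loc_Q$ should therefore involve a Hecke-stable thick subcategory, and by Theorem~\ref{intromain} the action restricts to any such choice. We have not shown that the action is faithful, that $\Aut_Q\neq0$ for large $n$ whenever $\Loc_Q\neq\varnothing$, or that the enhanced solution complexes of de Rham eigensheaves have $Q$-bounded models.
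\end{remark}

\end{document}
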